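\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\rank}{\operatorname{rank}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\av}{\operatorname{av}}
\newcommand{\Hg}{\mathcal H_g}
\newcommand{\cL}{\mathcal L}
\newcommand{\eps}{\varepsilon}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\SL}{\operatorname{SL}(2,\mathbb R)}
\newcommand{\SLZ}{\operatorname{SL}(2,\mathbb Z)}
\newcommand{\SO}{\operatorname{SO}(2,\mathbb R)}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{definition}{Definition}

\title[An exact and effective criterion]{An exact and effective criterion\\
for the non-uniform hyperbolicity\\ of the Kontsevich--Zorich cocycle}
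\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For any $\SL$-invariant ergodic probability measure on the moduli space of
abelian differentials, the number of positive Kontsevich--Zorich exponents is
shown to be the maximal rank of an increment of the period matrix along the
Teichm\"uller flow, and every positive exponent is bounded below explicitly in
terms of the cocycle at time one. Under the hypothesis of Forni's geometric
criterion we obtain a bound which is linear in the mass of the cusp. For Veech
surfaces it is expressed through the flat geometry of the periodic directions,
and regular polygons show that it is optimal up to a factor logarithmic in the
genus. For a surface tiled by $n$ squares, the exponent $\lambda_g$ is at least
$p/(160n^2)$, where $p$ is the proportion of Lagrangian surfaces in its
$\SLZ$-orbit.
\end{abstract}

\maketitle

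\section{Introduction}

Forni \cite{F2} proved that the Kontsevich--Zorich cocycle has no zero exponent
with respect to an $\SL$-invariant ergodic probability measure under two
assumptions: the measure has a local product structure, and its support
contains a surface made of parallel cylinders whose waist curves span a
Lagrangian subspace in homology. More generally, $k$ independent waist curves
give $k$ positive exponents (\cite{F2}, Theorem 4).

The qualitative theory has since been completed. The product structure is
automatic, by the theorem of Eskin and Mirzakhani \cite{EM}. Relying on that
theorem, Filip \cite{Fi2} determined the number of zero exponents from the
Zariski closure of the monodromy. He deduced that the number of positive
exponents is at least the rank of the second fundamental form of the Hodge
bundle, which answered a question of Forni, Matheus and Zorich \cite{FMZ}.

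These proofs analyze an exponent which is exactly zero, and they do not estimate
the positive ones. The formula of \cite{EKZ} and the lower bounds of
\cite{EKMZ} concern sums $\lambda_1+\dots+\lambda_k$ of \emph{leading}
exponents. The last exponents can be computed when the Hodge bundle splits into
small pieces, as in \cite{BM}, but we know of no quantitative form of the
criteria of Forni and Filip for a general invariant measure. This paper provides
such bounds, for a criterion which is both necessary and sufficient.

\medskip
Let $\Hg$ be the moduli space of abelian differentials of unit area on a surface
$S$ of genus $g\geq 2$, and let $g_t=\operatorname{diag}(e^t,e^{-t})$ be the
Teichm\"uller flow. The Kontsevich--Zorich cocycle is the parallel transport of
$H^1(S,\R)$ along this flow. Its singular values from $\omega$ to $g_t\omega$,
for the Hodge norms, are of the form $e^{\pm s_i(\omega,t)}$, with
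$$
|t|=s_1(\omega,t)\geq s_2(\omega,t)\geq\dots\geq s_g(\omega,t)\geq 0\,.
$$
Throughout the paper $\mu$ is an $\SL$-invariant ergodic probability measure on
$\Hg$. Its exponents $1=\lambda^\mu_1\geq\dots\geq\lambda^\mu_g\geq0$ are the
almost sure limits of $s_i(\omega,t)/t$ as $t\to+\infty$. We write $\Pi(\omega)$
for the period matrix of the Riemann surface carrying $\omega$, in a canonical
homology basis which is kept fixed along the flow.

\begin{definition}
The \emph{period rank} of $\mu$ is the integer
$$
\rho(\mu):=\max\{\rank\,(\Pi(g_t\omega)-\Pi(\omega)) :
\omega\in\supp\mu,\ t\in\R\}\,.
$$
\end{definition}

Our first result determines the number of positive exponents and bounds each of
them from below.

\begin{theorem}\label{thm:exact}
The measure $\mu$ has exactly $\rho(\mu)$ positive exponents. For every
$k\leq\rho(\mu)$ the number
$$
\beta_k(\mu):=\int_{\Hg} s_1(\omega,1)^2\cdots s_k(\omega,1)^2\,d\mu(\omega)
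$$
is positive, and
\begin{equation}\label{eq:exact}
\lambda^\mu_k\geq\exp\bigl(-10^{3g}/\beta_k(\mu)\bigr)\,.
\end{equation}
\end{theorem}

In particular, the cocycle is non-uniformly hyperbolic if and only if the period
matrix has an invertible increment along a single orbit segment in the support.
The first sentence of the theorem can also be extracted from \cite{EM} and
\cite{Fi2}; the estimate \eqref{eq:exact} is the main point. Our proof of both
uses neither the classification of invariant measures nor the monodromy.

Let $1=\Lambda_1(\omega)\geq\dots\geq\Lambda_g(\omega)\geq0$ be the squares of
the singular values of the second fundamental form
$$
B_\omega(\alpha,\beta)=\frac i2\int_S\frac{\alpha\beta}{\omega}\,\bar\omega\,,
\qquad\alpha,\beta\in H^{1,0}(S)\,,
$$
with respect to the Hermitian product $\frac i2\int\alpha\wedge\bar\beta$. We
shall see that
\begin{equation}\label{eq:betaB}
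\beta_k(\mu)\geq 2^{-k}\int_{\Hg}\Lambda_1\cdots\Lambda_k\,d\mu\,,
\end{equation}
so that \eqref{eq:exact} contains an effective form of Filip's inequality.

\medskip
Under Forni's hypothesis much better bounds hold. Following \cite{F2}, the
\emph{homological dimension} of a completely periodic foliation is the dimension
of the span $\cL\subset H_1(S,\R)$ of its closed leaves, and the foliation is
\emph{Lagrangian} when this dimension is $g$. The homological dimension of $\mu$
is the maximum over the completely periodic horizontal foliations of
differentials in $\supp\mu$.

\begin{theorem}\label{thm:linear}
For every $k\in\{1,\dots,g\}$,
\begin{equation}\label{eq:linear}
\lambda^\mu_k+\dots+\lambda^\mu_g\geq\frac12\,
\mu\Bigl\{\Lambda_1+\dots+\Lambda_k>k-\frac1{30k}\Bigr\}\,.
\end{equation}
The right-hand side is positive if $\mu$ has homological dimension at least $k$.
\end{theorem}

The estimate can be sharpened for Veech surfaces, and expressed in flat terms.
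Let $\omega$ be horizontally periodic. Denote by $w_j$ the circumference of its
$j$-th cylinder, by $m_j$ the modulus (height over circumference) and by
$\gamma_j$ the closed leaf at mid-height. For a linear form $\ell$ on $\cL$, set
$$
q(\ell):=\sum_j m_j\,\ell(\gamma_j)^2\,,\qquad
N(\ell):=\inf_\eta\int_S|\eta|^2\,,
$$
where $\eta$ ranges over the piecewise smooth closed real $1$-forms whose
restriction to each $\gamma_j$ is $\ell(\gamma_j)\,dx/w_j$. Both are positive
quadratic forms, and $N\geq q$ by the Cauchy--Schwarz inequality.

\begin{definition}
The \emph{distortions} $1\leq R_1(\omega)\leq\dots\leq R_d(\omega)$, where
$d=\dim\cL$, are the eigenvalues of $N$ with respect to $q$.
\end{definition}

Any choice of test forms bounds the distortions from above. For $z=x+iy$ in the
upper half-plane, let
$$
\omega_z:=y^{-1/2}(\re\omega+z\im\omega)\,.
$$
Suppose that $\omega$ lies in the orbit of a Veech surface, and let
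$\mathcal C$ be its Teichm\"uller curve or a finite cover of it. If the quotient
of the horodisk $\{\omega_z:y>1\}$ by its stabilizer embeds in $\mathcal C$, we
call the image a \emph{cusp neighborhood based at} $\omega$. Its \emph{mass} is
its hyperbolic area divided by that of $\mathcal C$.

\begin{theorem}\label{thm:Veech}
Let $\mu$ be supported on the orbit of a Veech surface. Consider disjoint cusp
neighborhoods of masses $p^{(1)},\dots,p^{(l)}$, based at differentials
$\omega^{(1)},\dots,\omega^{(l)}$ whose horizontal foliations have homological
dimension at least $k$. Then
\begin{equation}\label{eq:Veech}
\lambda^\mu_k+\dots+\lambda^\mu_g\geq\frac1{50}\sum_{j=1}^l
\frac{p^{(j)}}{R_1(\omega^{(j)})+\dots+R_k(\omega^{(j)})}\,.
\end{equation}
\end{theorem}

For the double regular $(2g+1)$-gon and $k=g$, the right-hand side is at least
$c/(g\log g)$ with an absolute constant $c>0$, whereas
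$\lambda^\mu_g=1/(2g-1)$. Hence \eqref{eq:Veech} cannot be improved by a factor
larger than $O(\log g)$. For square-tiled surfaces it takes a combinatorial
form.

\begin{corollary}\label{cor:origami}
Let $\mu$ be supported on the orbit of a surface tiled by $n$ squares. Let $p_k$
be the proportion of surfaces in its $\SLZ$-orbit whose horizontal foliation has
homological dimension at least $k$. Then
$$
\lambda^\mu_k+\dots+\lambda^\mu_g\geq\frac{p_k}{160\,n^2}\,.
$$
\end{corollary}

All of our bounds depend on the measure. A lower bound for the positive
exponents in terms of $g$ alone does exist. Indeed, by \cite{EMM} any sequence
of ergodic invariant measures has a subsequence converging to one whose support
contains theirs, so the non-zero values of $\beta_k$ do not accumulate at zero
(one may also use the continuity theorem of \cite{BEW}). This argument is
ineffective, and we have not been able to make the resulting constant explicit.
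Nor do we know whether the right-hand side of \eqref{eq:exact} can be replaced
by a power of $\beta_k(\mu)$.

\medskip
The proof of Theorem~\ref{thm:exact} starts from a complex Lagrangian subspace
which Filip attached to the unstable space in \cite{Fi2}, \S2. When the last
exponents are small, this subspace is almost flat. We average it over all
directions and produce an almost flat endomorphism which respects the Hodge
decomposition. This step is a quantitative substitute for the semisimplicity
theorem of \cite{Fi1}. It adapts Corlette's integration by parts \cite{Co} and
the use of the logarithm of a metric, familiar from the work of Uhlenbeck and
Yau \cite{UY}. Theorems~\ref{thm:linear} and~\ref{thm:Veech} rest on estimates
valid for \emph{every} isotropic subspace. This removes the transversality
argument of \cite{F2}, which is not effective.

Section~\ref{sec:formulas} puts Forni's formulas in the form that we need.
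The almost flat endomorphism is built in section~\ref{sec:flat}, and
section~\ref{sec:cusp} contains the estimates near a cusp. The three theorems
are proved in section~\ref{sec:proofs}. Section~\ref{sec:appl} treats orbit
closures, square-tiled surfaces and regular polygons.

\section{Formulas for the last exponents}\label{sec:formulas}

We identify the Teichm\"uller disk $\SO\backslash\SL\,\omega$ with the unit
disk, so that $g_t(e^{i\theta}\omega)$ has coordinate
$\zeta=e^{-2i\theta}\tanh t$. The Teichm\"uller metric is
$|d\zeta|/(1-|\zeta|^2)$. We denote its Laplacian by $\triangle$ and its disk of
radius $t$ about the origin by $D_t$. Writing $\av$ for mean values, Green's
formula reads
\begin{equation}\label{eq:Green}
\frac{d}{dt}\av_{\partial D_t}u=\tfrac12\tanh t\,\av_{D_t}\triangle u\,.
\end{equation}

We extend the Hodge norm of $H^1(S,\R)$ to a Hermitian norm on $H^1(S,\C)$, and
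we give homology the dual norm. The spaces $H^{1,0}$ and $H^{0,1}$ are
orthogonal. On them the square of the norm equals, respectively, plus and minus
the flat Hermitian form $i\int\alpha\wedge\bar\alpha$.

Let $c_1,\dots,c_g$ be a basis of a Lagrangian subspace of $H^1(S,\R)$ which is
orthonormal at $\zeta=0$. Write $c_j=(\alpha_j+\bar\alpha_j)/\sqrt2$ with
$\alpha_j$ holomorphic. The $\alpha_j$ form an orthonormal basis of
$H^{1,0}(0)$, and every such basis arises in this way. The period map $Z$ is
defined by
$$
H^{1,0}(\zeta)=\Bigl\{\sum_j x_j\alpha_j+\sum_j(Z(\zeta)x)_j\,\bar\alpha_j :
x\in\C^g\Bigr\}\,.
$$
The following facts are standard (for the derivative, see \cite{FMZ}, \S2). The
matrix $Z(\zeta)$ is symmetric, has norm less than $1$ and is holomorphic in
$\zeta$. Since $Z(0)=0$, the Schwarz lemma gives $\|Z(\zeta)\|\leq|\zeta|$. The
singular values of $Z(e^{-2i\theta}\tanh t)$ are
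$\tanh s_j(e^{i\theta}\omega,t)$. The derivative $Z'(0)$ is the matrix of the
second fundamental form, so its singular values are
$\Lambda_j(\omega)^{1/2}$. Finally,
\begin{equation}\label{eq:rank}
\rank Z(\zeta)=g-\dim\bigl(H^{1,0}(\zeta)\cap H^{1,0}(0)\bigr)
=\rank\,(\Pi(\zeta)-\Pi(0))\,.
\end{equation}

For a matrix $Y$ of norm less than $1$, set
$$
\Psi(Y):=-\tfrac12\log\det(I-Y^*Y)\,.
$$
If $Y$ is holomorphic in $\zeta$, we have the usual expression of the Bergman
metric, in which $\|\cdot\|_{\HS}$ is the Hilbert--Schmidt norm:
\begin{equation}\label{eq:Levi}
2\,\partial_\zeta\partial_{\bar\zeta}\Psi(Y)
=\|(I-YY^*)^{-1/2}\,Y'\,(I-Y^*Y)^{-1/2}\|_{\HS}^2\,.
\end{equation}

Now let $E\subset H^1(S,\R)$ be isotropic of dimension $r<g$, and let $E^\perp$
be its symplectic orthogonal. Choose the basis so that $c_1,\dots,c_r$ span $E$.
Split $Z$ into blocks according to $\C^g=\C^r\oplus\C^{g-r}$, and put
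$$
X:=(I-Z_{11})^{-1}Z_{12}\,,\qquad\tau:=Z_{22}+Z_{21}X\,.
$$
A class belongs to $E^\perp_\C$ when its coefficients on $\alpha_j$ and
$\bar\alpha_j$ agree for all $j\leq r$. Thus $H^{1,0}(\zeta)\cap E_\C^\perp$
consists of the classes
\begin{equation}\label{eq:alphav}
\alpha_v(\zeta)=\sqrt2\sum_{j\leq r}(Xv)_j\,c_j+\sum_{j>r}v_j\,\alpha_j
+\sum_{j>r}(\tau v)_j\,\bar\alpha_j\,,\qquad v\in\C^{g-r}\,,
\end{equation}
and
\begin{equation}\label{eq:normv}
\|\alpha_v(\zeta)\|_\zeta^2=|v|^2-|\tau(\zeta)v|^2\,.
\end{equation}
In other words, $\tau$ is the period map of the Hodge structures induced on
$E^\perp/E$. Define
$$
F(\omega,E):=\|\tau'(0)\|_{\HS}^2=\sum_{i,j>r}|Z_{ij}'(0)|^2\,.
$$
This does not change when $\omega$ is rotated, so $F(\cdot,E)$ is a function on
the Teichm\"uller disk. Moving the origin changes $\Psi(\tau)$ by a harmonic
function. Therefore \eqref{eq:Levi} gives, on the whole disk,
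\begin{equation}\label{eq:laptau}
\triangle\Psi(\tau)=2F(\cdot,E)\,,\qquad
\triangle\Psi(Z)=2(\Lambda_1+\dots+\Lambda_g)\,.
\end{equation}
In this notation Forni's variational formula (\cite{F1}, \S5; \cite{F2},
Lemma~1) is
\begin{equation}\label{eq:var}
\triangle\log\|c_1\wedge\dots\wedge c_r\|
=2(\Lambda_1+\dots+\Lambda_g)-2F(\cdot,E)\,.
\end{equation}

Given $\mu$ and $k$, let $r\in\{0,\dots,k-1\}$ be the number of exponents
strictly larger than $\lambda_k^\mu$, and let
$$
E^+(\omega):=\Bigl\{c\in H^1(S,\R):
\limsup_{t\to+\infty}\frac1t\log\|c\|_{g_{-t}\omega}<-\lambda_k^\mu\Bigr\}\,.
$$
For almost every $\omega$ this is the Oseledets space of the first $r$
exponents. It is isotropic, and we set $F^+(\omega):=F(\omega,E^+(\omega))$.

\begin{lemma}\label{lem:tail}
On each Teichm\"uller disk, $E^+(\omega)$ depends only on the endpoint $\xi$ of
the ray $\{g_{-t}\omega:t\geq0\}$; we denote it by $E_\xi$. Moreover,
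\begin{equation}\label{eq:tail}
\int_{\Hg}F^+d\mu\leq
\min\bigl\{g\lambda_k^\mu\,,\ (k-r)(\lambda^\mu_k+\dots+\lambda^\mu_g)\bigr\}\,.
\end{equation}
\end{lemma}

\begin{proof}
Two rays with the same endpoint stay at bounded distance, and the Hodge norms at
two points at distance $t$ differ by a factor at most $e^t$. This proves the
first claim. By the Kontsevich--Zorich formula, the sum of the $g$ exponents is
$\int\sum\Lambda_j\,d\mu$. By Forni's formula, which applies because
$\lambda^\mu_r>\lambda^\mu_{r+1}$ if $r\geq1$, the sum of the first $r$ is
$\int(\sum\Lambda_j-F^+)\,d\mu$ (\cite{F2}, Corollary~1 and Theorem~5). Hence
$\int F^+d\mu=\lambda^\mu_{r+1}+\dots+\lambda^\mu_g$. Since
$\lambda^\mu_{r+1}=\dots=\lambda^\mu_k$, this gives \eqref{eq:tail}.
\end{proof}

By Fubini's theorem, on the disk of $\mu$-almost every $\omega$ the space
$E_\xi$ is isotropic of dimension $r$ for Lebesgue almost every $\xi$.

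\section{Almost flat endomorphisms}\label{sec:flat}

We keep $\mu$, $k$ and $r$ as in Lemma~\ref{lem:tail}. Consider the bundle
$V:=\bigwedge^gH^1(S,\C)$, of rank at most $4^g$. It carries the Hodge metric
and the orthogonal splitting
$$
V=V_0\oplus\dots\oplus V_g\,,\qquad
V_p:={\textstyle\bigwedge^{g-p}}H^{1,0}\otimes{\textstyle\bigwedge^p}H^{0,1}\,.
$$
The flat connection is $D=\nabla+\Theta$. Here $\nabla$ is unitary and preserves
the splitting, while $\Theta$ is self-adjoint and is induced by the second
fundamental form and its adjoint. We always differentiate along the
Teichm\"uller flow, and we denote $\nabla$ by a dot. Thus $\Theta_\omega$ is an
endomorphism of norm at most $g$.

Let $J_\theta$ act on $V_p$ as $e^{-2ip\theta}$. The parts of $\Theta_\omega$
and $\dot\Theta_\omega$ which raise $p$ are induced by $Z'(0)$ and $Z''(0)$,
since the Christoffel symbols of both disks vanish at the origin. Replacing
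$\omega$ by $e^{i\theta}\omega$ multiplies them by $e^{-2i\theta}$ and
$e^{-4i\theta}$. Consequently $\dot\Theta$ is bounded, and
\begin{equation}\label{eq:rot}
\Theta_{e^{i\theta}\omega}=J_\theta\Theta_\omega J_\theta^{-1}\,,\qquad
\int_0^{2\pi}\dot\Theta_{e^{i\theta}\omega}\,d\theta=0\,.
\end{equation}

Following \cite{Fi2}, we associate to an isotropic subspace $E$ of dimension $r$
the $g$-dimensional space $E_\C\oplus(H^{1,0}\cap E^\perp_\C)$. Let $w\in V$ be
a unit vector in its top exterior power. By \eqref{eq:alphav} we may take for
$w(\zeta)$ the normalization of
\begin{equation}\label{eq:w}
c_1\wedge\dots\wedge c_r\wedge\bigwedge_{i>r}
\Bigl(\alpha_i+\sum_{j>r}\tau_{ji}(\zeta)\,\bar\alpha_j\Bigr)\,.
\end{equation}
Let $\Sigma(\omega)$ be the mean over $\theta$ of the orthogonal projections
$ww^*$ associated to the spaces $E^+(e^{i\theta}\omega)$. It is an
$\SO$-invariant measurable section of $\operatorname{End}V$, and
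$0\leq\Sigma\leq I$. Formula \eqref{eq:w} at $\zeta=0$ shows that, for a unit
vector $f$ of the line $V_0$,
\begin{equation}\label{eq:Sigma}
\Sigma(V)\subset V_0\oplus\dots\oplus V_r\,,\qquad
\langle\Sigma f,f\rangle=2^{-r}\,.
\end{equation}

\begin{lemma}\label{lem:Sigma}
The section $\Sigma$ is smooth along almost every Teichm\"uller disk. Let
$\eps>0$ satisfy $\eps\geq\int F^+d\mu$, and put
$$
A:=\Sigma+\eps I\,,\qquad M:=\dot A+\Theta A+A\Theta\,.
$$
Then the operator norm of $A^{-1/2}MA^{-1/2}$ is a bounded function on $\Hg$,
and its norm in $L^2(\mu)$ is at most $4g$.
\end{lemma}

\begin{proof}
Let $K(\zeta,\xi)$ be the Poisson kernel and $d\xi$ the normalized Lebesgue
measure on the circle. By Lemma~\ref{lem:tail},
$$
\Sigma(\zeta)=\int K(\zeta,\xi)\,w_\xi(\zeta)w_\xi(\zeta)^*\,d\xi\,,
$$
where $w_\xi$ is associated to the fixed subspace $E_\xi$. The projection $ww^*$
is smooth in $(\zeta,E)$ and the Grassmannian is compact, so $\Sigma$ is smooth.

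We differentiate at $\zeta=0$, where $K=1$ and $|\dot K|\leq2$. The flat
derivative $e_\xi$ of \eqref{eq:w} is orthogonal to $w_\xi$ and satisfies
$\|e_\xi\|^2=F(\omega,E_\xi)$. After normalization,
$$
\dot w_\xi+\Theta w_\xi=e_\xi+\kappa_\xi w_\xi\,,\qquad
\kappa_\xi=\langle\Theta w_\xi,w_\xi\rangle\in[-g,g]\,.
$$
It follows that
$$
M=2\eps\Theta+\int\bigl((2\kappa_\xi+\dot K)\,w_\xi w_\xi^*
+e_\xi w_\xi^*+w_\xi e_\xi^*\bigr)\,d\xi\,.
$$
Let $b(\omega)^2:=\int F(\omega,E_\xi)\,d\xi$ and
$|x|_\Sigma^2:=\langle\Sigma x,x\rangle$. The Cauchy--Schwarz inequality gives,
for $x,y\in V$,
\begin{align*}
|\langle Mx,y\rangle|&\leq2g\eps\|x\|\|y\|+(2g+2)|x|_\Sigma|y|_\Sigma
+b\,|x|_\Sigma\|y\|+b\,\|x\||y|_\Sigma\\
&\leq(2g+2+2b/\sqrt\eps)\,\|A^{1/2}x\|\,\|A^{1/2}y\|\,.
\end{align*}
The function $b$ is bounded, and $\int b^2d\mu=\int F^+d\mu\leq\eps$ by rotation
invariance. The lemma follows, since $2g+4\leq4g$.
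\end{proof}

The next lemma converts this bound into a small relative variation, and it is
here that the $\SL$-invariance of $\mu$ is essential.

\begin{lemma}\label{lem:flat}
Let $\eps>0$ satisfy $\eps\geq\int F^+d\mu$ and $T:=\log(1+1/\eps)\geq2$. There
is a measurable section $U_0$ of $\operatorname{End}V$, smooth along almost
every Teichm\"uller disk, such that
\begin{enumerate}
\item the image of $U_0$ is contained in $V_0\oplus\dots\oplus V_r$;
\item $U_0$ acts on the line $V_0$ as a scalar not smaller than $2^{-r}T$;
\item $\int\|DU_0\|_{\HS}^2\,d\mu\leq64\,g^24^g\,T$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $U:=\log(A/\eps)=\log(I+\Sigma/\eps)$. Its eigenvalues $u_i$ lie in $[0,T]$,
and those of $A$ are $a_i=\eps e^{u_i}$. In an orthonormal basis of eigenvectors
at a given point, the derivative of the matrix logarithm is
$$
\dot U_{ij}=\frac{u_i-u_j}{a_i-a_j}\,\dot A_{ij}\,,
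$$
where the quotient means $1/a_i$ if $a_i=a_j$. By the definition of $M$,
\begin{equation}\label{eq:Udot}
\dot U_{ij}+h_{ij}\Theta_{ij}=Y_{ij}\,,
\end{equation}
where
$$
h_{ij}:=(u_i-u_j)\coth\frac{u_i-u_j}2\,,\qquad
Y_{ij}:=\frac{u_i-u_j}{a_i-a_j}\,M_{ij}\,.
$$
We have $|u_i-u_j|\leq h_{ij}\leq|u_i-u_j|+2\leq2T$. The logarithmic mean is at
least the geometric mean, so $|Y_{ij}|\leq|M_{ij}|/\sqrt{a_ia_j}$. Let
$\|\cdot\|_2$ denote the $L^2(\mu)$ norm of the Hilbert--Schmidt norm. By
Lemma~\ref{lem:Sigma},
$$
\|Y\|_2\leq4g\,2^g\,,\qquad\|\Theta\|_2\leq g\,2^g\,.
$$

The function $\tr(U\Theta)$ and its derivative along the flow are bounded, so
that derivative has integral zero. Also $\int\tr(U\dot\Theta)\,d\mu=0$ by
\eqref{eq:rot}, because $U$ and $\mu$ are rotation invariant. Hence
$\int\tr(\dot U\Theta)\,d\mu=0$. Pairing \eqref{eq:Udot} with $\Theta$, we find
\begin{equation}\label{eq:energy}
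\int\sum_{i,j}h_{ij}|\Theta_{ij}|^2\,d\mu=\int\tr(Y\Theta)\,d\mu
\leq4g^24^g\,.
\end{equation}
Since $|u_i-u_j|^2\leq Th_{ij}$ and $h_{ij}^2\leq2Th_{ij}$, formulas
\eqref{eq:Udot} and \eqref{eq:energy} yield two separate bounds:
\begin{equation}\label{eq:two}
\begin{aligned}
\|[\Theta,U]\|_2&\leq2g\,2^g\sqrt T\,,\\
\|\dot U\|_2&\leq4g\,2^g+2g\,2^g\sqrt{2T}\leq6g\,2^g\sqrt T\,.
\end{aligned}
\end{equation}

Let $U_0$ be the block diagonal part of $U$, that is,
$$
U_0:=\frac1{2\pi}\int_0^{2\pi}J_\theta^{-1}UJ_\theta\,d\theta\,.
$$
The operators $J_\theta$ are unitary and $\nabla$-parallel, so
$\|\dot U_0\|_2\leq\|\dot U\|_2$. By \eqref{eq:rot},
$$
[\Theta_\omega,J_\theta^{-1}U(\omega)J_\theta]
=J_\theta^{-1}\,[\Theta,U](e^{i\theta}\omega)\,J_\theta\,,
$$
and therefore $\|[\Theta,U_0]\|_2\leq\|[\Theta,U]\|_2$. As
$DU_0=\dot U_0+[\Theta,U_0]$, property (3) follows from \eqref{eq:two}.

The operators $U$ and $\Sigma$ have the same image, and $U\geq T\Sigma$ by
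concavity of the logarithm. Thus \eqref{eq:Sigma} gives properties (1) and (2).
\end{proof}

\section{Asymptotic estimates}\label{sec:cusp}

No measure is involved in this section. We show that $F(\cdot,E)$ is large on
average near a cusp, whatever the position of the isotropic subspace $E$.

\begin{lemma}\label{lem:disk}
Suppose that $\Lambda_1(\omega)+\dots+\Lambda_k(\omega)>k-1/(30k)$, and define
$t$ by $e^{2t}=8k$. For every isotropic subspace $E$ of dimension $r<k$,
$$
\int_t^{t+1}\av_{D_s}F(\cdot,E)\,ds\geq k-r-\frac12\,.
$$
\end{lemma}

\begin{proof}
By Takagi's factorization we can choose the basis $(\alpha_j)$ so that $Z'(0)$
is diagonal with entries $\Lambda_j(\omega)^{1/2}$. (It need not be adapted to
$E$.) Let $\iota:\C^k\to\C^g$ be the inclusion and let $Y:=\iota^*Z\iota$. Since
$I-YY^*\geq\iota^*(I-ZZ^*)\iota$, the matrix
$$
(I-YY^*)^{-1/2}\,\iota^*\,(I-ZZ^*)^{1/2}
$$
has norm at most $1$, and the same is true with $Y^*Y$ and $Z^*Z$. Thus
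\eqref{eq:Levi} implies $\triangle\Psi(Y)\leq\triangle\Psi(Z)$.

Put $\psi(s):=\av_{\partial D_s}\Psi(Y)$. The logarithm of the norm of a flat
$r$-vector is $r$-Lipschitz. Hence \eqref{eq:Green}, \eqref{eq:laptau} and
\eqref{eq:var} give
\begin{equation}\label{eq:psi}
\av_{D_s}F(\cdot,E)\geq\tanh s\,\av_{D_s}F(\cdot,E)\geq\psi'(s)-r\,.
\end{equation}

By the Schwarz lemma, $\psi(s)\leq k\log\cosh s$. For a lower bound, note that
$$
\Psi(Y)=-\frac12\log\det\begin{pmatrix}I&Y\\Y^*&I\end{pmatrix}
$$
is convex and is unchanged when $Y$ is multiplied by a unit complex number. The
mean over $\theta$ of $e^{-i\theta}Y(e^{i\theta}\tanh s)$ is
$\tanh s\cdot Y'(0)$. By Jensen's inequality,
\begin{align*}
\psi(s)&\geq k\log\cosh s-\frac12\sum_{j\leq k}
\log\bigl(1+(1-\Lambda_j(\omega))\sinh^2s\bigr)\\
&\geq k\log\cosh s-\frac{\sinh^2s}{60k}\,.
\end{align*}
Now $k\tanh t\geq k-1/4$ and $\sinh^2(t+1)\leq2e^2k\leq15k$. Therefore
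$\psi(t+1)-\psi(t)\geq k-1/2$, and it remains to integrate \eqref{eq:psi}.
\end{proof}

For the rest of the section, $\omega$ is horizontally periodic, with distortions
$R_1,\dots,R_d$, and we parametrize its disk by $z\mapsto\omega_z$. Let
$\ell_1,\dots,\ell_d$ be a $q$-orthonormal basis of $\cL^*$ which diagonalizes
$N$, with $N(\ell_j)=R_j$. Let $\delta_1,\dots,\delta_d$ be the dual basis of
$\cL$.

\begin{lemma}\label{lem:cyl}
Let $z=x+iy$ with $y\geq1$. For all $t_1,\dots,t_d\in\C$,
\begin{equation}\label{eq:cyl}
\sum_j\frac{|t_j|^2}{y-1+R_j}\leq\Bigl\|\sum_jt_j\delta_j\Bigr\|_z^2
\leq\sum_j\frac{|t_j|^2}y\,.
\end{equation}
Furthermore, $1-\Lambda_j(\omega_z)\leq4R_j/y$ for all $j\leq d$.
\end{lemma}

\begin{proof}
For $\ell\in\cL^*$, let $c_\ell$ be the real cohomology class of least norm at
$z$ which restricts to $\ell$. Let $\eta_1$ and $\eta_2$ be the horizontal and
vertical components of its harmonic representative in the flat metric of
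$\omega_z$. The cylinders of $\omega_z$ have moduli $ym_j$, so the
Cauchy--Schwarz inequality on each closed leaf gives
\begin{equation}\label{eq:CS}
\|c_\ell\|_z^2\geq\int_S\eta_1^2\geq y\,q(\ell)\,.
\end{equation}
Up to scale, $\omega_z$ is obtained from $\omega$ by cutting along each
$\gamma_j$ and inserting, with some twist, a cylinder of modulus $(y-1)m_j$. A
form competing in the definition of $N(\ell)$ extends to the inserted cylinders
by $\ell(\gamma_j)\,dx/w_j$. The extension is closed, whatever the twists.
Harmonic forms minimize the energy, hence
\begin{equation}\label{eq:test}
\|c_\ell\|_z^2\leq(y-1)\,q(\ell)+N(\ell)\,.
\end{equation}
The norm $\ell\mapsto\|c_\ell\|_z$ is dual to the Hodge norm on $\cL$. This
proves \eqref{eq:cyl} for real coefficients, hence for complex ones.

Evaluate $\re B_{\omega_z}$ on the holomorphic form with real part $c$. This
defines a quadratic form in $c\in H^1(S,\R)$, whose eigenvalues with respect to
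the Hodge norm are $\pm\Lambda_j(\omega_z)^{1/2}$. Its value at $c_\ell$ is
$\int(\eta_1^2-\eta_2^2)$. For $\ell$ in the span of $\ell_1,\dots,\ell_j$,
formulas \eqref{eq:CS} and \eqref{eq:test} show that this value is at least
$$
2y\,q(\ell)-\|c_\ell\|_z^2\geq\Bigl(\frac{2y}{y+R_j}-1\Bigr)\|c_\ell\|_z^2
\geq\Bigl(1-\frac{2R_j}y\Bigr)\|c_\ell\|_z^2\,.
$$
By the min-max principle $1-\Lambda_j(\omega_z)^{1/2}\leq2R_j/y$, which implies
the last claim.
\end{proof}

Lemmas~\ref{lem:disk} and~\ref{lem:cyl} would prove Theorem~\ref{thm:Veech} with
the loss of a factor of order $k$. We avoid this loss by using the whole
horodisk.

\begin{lemma}\label{lem:horo}
Let $k\leq d$ and $R:=R_1+\dots+R_k$. For every isotropic subspace $E$ of
dimension $r<k$ and every $\xi\in\R$,
$$
\int_{y>1}F(\omega_z,E)\,\frac{y}{\pi|z-\xi|^2}\,\frac{dx\,dy}{y^2}
\geq\frac{k-r}{50R}\,.
$$
\end{lemma}

\begin{proof}
Let $y_0:=8eR$, and take any point $z_0=x_0+iy_0$ as the origin in the
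definition of $Z$, $X$ and $\tau$. Let $\nu$ be the harmonic measure of the
half-plane $\{y>1\}$ seen from $z_0$. We will show that $\tau$ has $k-r$ large
singular values on average over $\nu$.

We first bound the periods of the forms \eqref{eq:alphav}. Since $ZZ^*\leq I$,
we have $Z_{12}Z_{12}^*\leq I-Z_{11}Z_{11}^*$. Consequently
$$
XX^*\leq(I-Z_{11})^{-1}+(I-Z_{11}^*)^{-1}-I\,.
$$
The right-hand side is a positive harmonic function of $z$, equal to $I$ at
$z_0$. Hence $\int XX^*d\nu\leq I$. Let $\phi_j(z)$ be the linear form
$v\mapsto\alpha_v(z)(\delta_j)$. By \eqref{eq:alphav},
$$
\phi_j=\sqrt2\,b_1X+b_2+b_3\tau\,,
$$
where $b_1,b_2,b_3$ are constant row vectors. Their entries are the periods on
$\delta_j$ of classes which are orthonormal at $z_0$, so
$|b_1|^2+|b_2|^2+|b_3|^2\leq\|\delta_j\|^2_{z_0}\leq1/y_0$. As $\|\tau\|\leq1$,
\begin{equation}\label{eq:phi}
\int|\phi_j|^2d\nu\leq(\sqrt2\,|b_1|+|b_2|+|b_3|)^2\leq\frac4{y_0}\,.
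\end{equation}

Now let $z$ lie on the line $y=1$. Let $W\subset H^{1,0}(z)$ be the orthogonal
complement of the forms which vanish on $\delta_1,\dots,\delta_k$. Since $\cL$
is isotropic, any $\delta\in\cL_\C$ has restrictions of equal norm to $H^{1,0}$
and $H^{0,1}$, namely $\|\delta\|_z/\sqrt2$. Thus $\dim W=k$. For each
$\alpha\in W$ there is $\delta=\sum_{j\leq k}t_j\delta_j$ which restricts to
$\langle\cdot,\alpha\rangle$ on $H^{1,0}(z)$. By \eqref{eq:cyl},
$\sum|t_j|^2/R_j\leq2\|\alpha\|_z^2$. Applying the Cauchy--Schwarz inequality to
$\|\alpha\|_z^2=\sum t_j\alpha(\delta_j)$, we obtain
$$
\|\alpha\|_z^2\leq2\sum_{j\leq k}R_j|\alpha(\delta_j)|^2\,,
\qquad\text{for all }\alpha\in W\,.
$$
The space $W\cap E_\C^\perp$ has dimension at least $k-r$. By \eqref{eq:normv},
the matrix $I-\tau^*\tau$ therefore has at least $k-r$ eigenvalues not exceeding
$2\sum_{j\leq k}R_j|\phi_j(z)|^2$. Its other eigenvalues are at most $1$. By
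Jensen's inequality and \eqref{eq:phi},
$$
\int\Psi(\tau)\,d\nu\geq\frac{k-r}2\log\frac{y_0}{8R}=\frac{k-r}2\,.
$$

The function $\Psi(\tau)$ vanishes at $z_0$. By the Schwarz lemma it is
$O(\log(2+|z|))$ on $\{y\geq1\}$, and by \eqref{eq:laptau} its Euclidean
Laplacian is $F/(2y^2)$. Put $h:=y_0-1$ and $u:=y-1$, so that the Green function
of the half-plane is
$$
G(z)=\log\frac{|x-x_0+i(u+h)|}{|x-x_0+i(u-h)|}\,.
$$
The Poisson--Jensen formula turns the last inequality into
\begin{equation}\label{eq:GF}
\int_{y>1}G(z)\,F(\omega_z,E)\,\frac{dx\,dy}{y^2}\geq2\pi(k-r)\,.
\end{equation}

Finally, we average \eqref{eq:GF} over $x_0$ with respect to the Cauchy
distribution of center $\xi$ and scale $h$. For real $s$, the mean of
$\log|x-x_0+is|$ is $\log|x-\xi+i(|s|+h)|$. Hence the mean of $G(z)$ is
$$
\frac12\log\frac{(x-\xi)^2+(u+2h)^2}{(x-\xi)^2+(|u-h|+h)^2}
\leq\frac{4hu}{(x-\xi)^2+\max(u,h)^2}
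\leq\frac{4y_0^2}{h}\,\frac y{|z-\xi|^2}\,,
$$
where the last step uses $\max(u,h)\geq hy/y_0$. Since $y_0=8eR>21$, we have
$4y_0^2/h\leq100R$. The lemma follows.
\end{proof}

\section{Non-uniform hyperbolicity}\label{sec:proofs}

In the three proofs below, $r$, $E_\xi$ and $F^+$ are attached to $\mu$ and $k$
as in Lemma~\ref{lem:tail}.

\begin{proof}[Proof of Theorem~\ref{thm:exact}]
If $k>\rho(\mu)$, then by \eqref{eq:rank} $s_k(\omega,t)=0$ for all $t$ and all
$\omega\in\supp\mu$. Hence $\lambda_k^\mu=0$.

Let $k\leq\rho(\mu)$. For some $\omega\in\supp\mu$ the holomorphic function
$\bigwedge^kZ$ is not identically zero. It cannot vanish on the whole circle
$|\zeta|=\tanh1$, so $s_k(e^{i\theta}\omega,1)>0$ for some $\theta$. The support
is rotation invariant and $s_k$ is continuous. Therefore $\beta:=\beta_k(\mu)$
satisfies $0<\beta\leq1$.

Let $\eps:=\exp(-950^g/\beta)$, and suppose that $\int F^+d\mu\leq\eps$. Then
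Lemma~\ref{lem:flat} applies, with
\begin{equation}\label{eq:T}
T=\log(1+1/\eps)>950^g/\beta\,.
\end{equation}
Take a typical $\omega$ and a unit vector $f\in V_0(\omega)$, and transport $f$
by the flat connection. Over a time $s$ the norm on $V$ changes by a factor at
most $e^{gs}$. Hence
\begin{equation}\label{eq:transport}
\|U_0(g_1\omega)f-U_0(\omega)f\|_{g_1\omega}
\leq e^g\int_0^1\|DU_0\|_{\HS}(g_s\omega)\,ds\,.
\end{equation}

We examine the component in $V_k(g_1\omega)$ of the vector on the left. Write
$s_j=s_j(\omega,1)$. By the Cartan decomposition, there is an orthonormal basis
$(\alpha'_j)$ of $H^{1,0}(g_1\omega)$ such that, up to a unit complex number,
$$
f=\bigwedge_{j=1}^g(\cosh s_j\,\alpha'_j+\sinh s_j\,\bar\alpha'_j)\,.
$$
The component of $f$ in $V_k(g_1\omega)$ thus has norm at least $s_1\cdots s_k$.
The vector $U_0(\omega)f$ is a multiple of $f$ by a scalar at least $2^{-r}T$.
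The vector $U_0(g_1\omega)f$ has no component in $V_k(g_1\omega)$, because
$r<k$. So the left-hand side of \eqref{eq:transport} is at least
$2^{-r}T\,s_1\cdots s_k$. Squaring and integrating, we get
$$
4^{-r}T^2\beta\leq64\,g^2\,4^ge^{2g}\,T\,.
$$
As $r\leq g-1$ and $16g^2\leq8^g$, this implies $T\beta\leq(128e^2)^g<950^g$,
contrary to \eqref{eq:T}. We conclude that $\int F^+d\mu>\eps$. By
\eqref{eq:tail},
$$
\lambda^\mu_k\geq\eps/g\geq\exp(-10^{3g}/\beta)\,.\qedhere
$$
\end{proof}

To prove \eqref{eq:betaB}, observe that the coefficient of $\zeta^k$ in
$\bigwedge^kZ(\zeta)$ is $\bigwedge^kZ'(0)$, whose operator norm is
$(\Lambda_1\cdots\Lambda_k)^{1/2}$. Cauchy's formula on the circle
$|\zeta|=\tanh1$ gives
$$
(\tanh1)^{2k}\,\Lambda_1(\omega)\cdots\Lambda_k(\omega)\leq
\frac1{2\pi}\int_0^{2\pi}\prod_{j\leq k}
\tanh^2s_j(e^{i\theta}\omega,1)\,d\theta\,.
$$
It suffices to integrate, using $\tanh^21>1/2$ and $\tanh s\leq s$.

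\begin{proof}[Proof of Theorem~\ref{thm:linear}]
For each $z$ the map $\omega\mapsto\omega_z$ is the action of an upper
triangular matrix. It preserves $\mu$ and the backward endpoint $\xi$, hence the
space $E^+$. Therefore $\int F(\omega_z,E^+(\omega))\,d\mu(\omega)$ does not
depend on $z$. Averaging over $z$, we have for all $t>0$
$$
\int F^+d\mu=\int_{\Hg}\int_t^{t+1}
\av_{D_s}F(\cdot,E^+(\omega))\,ds\,d\mu(\omega)\,.
$$
The inner integral is non-negative. For $e^{2t}=8k$, Lemma~\ref{lem:disk} shows
that it is at least $(k-r)/2$ on the set which appears in \eqref{eq:linear}.
Together with \eqref{eq:tail}, this proves \eqref{eq:linear}.

Let $\omega\in\supp\mu$ be horizontally periodic of homological dimension at
least $k$. By Lemma~\ref{lem:cyl}, the set in \eqref{eq:linear} contains
$\omega_z$ as soon as $y>120k(R_1+\dots+R_k)$. This set is open and meets the
support, so it has positive measure.
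\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:Veech}]
Consider one of the cusp neighborhoods. Let $p$ be its mass, $\omega$ its base
point, and $z\mapsto z+w$, with $w>0$, the generator of its stabilizer. A unit
tangent vector is described by its foot point $z$ and its backward endpoint
$\xi$. In these coordinates the normalized Liouville measure, which projects to
$\mu$, is
$$
\frac pw\cdot\frac{y\,d\xi}{\pi|z-\xi|^2}\,\frac{dx\,dy}{y^2}\,.
$$
The stabilizer translates $z$ and $\xi$ simultaneously, so
$\{y>1,\ 0\leq\xi<w\}$ is a fundamental domain. The value of $F^+$ at $(z,\xi)$
is $F(\omega_z,E_\xi)$. We integrate first over $z$ and apply
Lemma~\ref{lem:horo} with $E=E_\xi$. The neighborhood thus contributes at least
$$
\frac{(k-r)\,p}{50\,(R_1(\omega)+\dots+R_k(\omega))}
$$
to $\int F^+d\mu$. We sum over the neighborhoods and conclude by
\eqref{eq:tail}.
\end{proof}

\section{Applications}\label{sec:appl}

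\subsection{Orbit closures}

By \cite{EMM}, the orbit closure of any $\omega\in\Hg$ is the support of an
$\SL$-invariant ergodic probability measure $\mu_\omega$. Chaika and Eskin
\cite{CE} proved that $s_j(e^{i\theta}\omega,t)/t$ converges to
$\lambda_j^{\mu_\omega}$ for every $\omega$ and almost every $\theta$. With
these results the criterion can be tested on the germ of the period matrix at
the given surface, with no knowledge of its orbit closure.

\begin{corollary}
For every $\omega\in\Hg$ and all $t$ outside a closed discrete subset of $\R$,
the number of positive exponents of $\mu_\omega$ equals
$\rank\,(\Pi(g_t\omega)-\Pi(\omega))$.
\end{corollary}

\begin{proof}
Let $k$ be the number of positive exponents. By Theorem~\ref{thm:exact} the rank
never exceeds $k$. By \cite{CE}, $s_k(e^{i\theta}\omega,t)>0$ for some $\theta$
and $t$. Hence $\bigwedge^kZ$ is not identically zero, and its zeros are
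isolated in the disk.
\end{proof}

\subsection{Square-tiled surfaces}

The distortions of a square-tiled surface are controlled by the number of
squares.

\begin{lemma}\label{lem:origami}
For the horizontal direction of a surface tiled by $n$ squares,
$R_1+\dots+R_d\leq3n^2$.
\end{lemma}

\begin{proof}
The forms $q$ and $N$ are scale invariant, so we use unit squares. The curves
$\gamma_j$ and the singular leaves cut the surface into half-cylinders. Consider
the dual graph. Its vertices are the half-cylinders, and its edges are the
curves $\gamma_j$ and the unit segments of the singular leaves. Choose a
spanning tree within each component of $S\setminus\bigcup\gamma_j$, and extend
their union to a spanning tree of the graph. The relations among the classes
$[\gamma_j]$ are generated by the boundaries of these components. Hence exactly
$d$ of the curves, say $\gamma_1,\dots,\gamma_d$, lie outside the tree.

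Each of them closes up a simple cycle in the graph. Intersection with these
cycles gives a basis $\ell'_1,\dots,\ell'_d$ of $\cL^*$ such that, for
$i,j\leq d$, the number $|\ell'_i(\gamma_j)|$ is $1$ if $i=j$ and $0$ otherwise.
Since $q(\ell)\geq\sum_{j\leq d}m_j\ell(\gamma_j)^2$ and $1/m_j\leq w_j$,
$$
R_1+\dots+R_d\leq\sum_{j\leq d}\frac{N(\ell'_j)}{m_j}\leq n\max_jN(\ell'_j)\,.
$$

Fix one of the cycles. We prescribe the form $\pm dx$ on each unit segment that
it crosses, according to the sign of the crossing, and $0$ on the other
segments. Consider a half-cylinder $\R/w\Z\times[0,h/2]$, with the singular
leaves at $y=0$; here $w,h\geq1$. Its boundary data $c(x)\,dx$ are zero, or
supported on one segment, or supported on two segments with opposite signs.
Hence $c=a/w+f'$, with $a\in\{0,\pm1\}$ and a periodic function $f$ satisfying
$|f|\leq1/2$ and $\int f'^2\leq2$. Put $\chi(y):=\max(0,1-2y)$ and
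$$
\eta:=\frac aw\,dx+d\bigl(\chi(y)f(x)\bigr)\,.
$$
The energy of $\eta$ is at most $h/(2w)+1/3+w/2$, which is less than three times
the area $wh/2$. These forms glue to a competitor for $N(\ell'_j)$. Hence
$N(\ell'_j)\leq3n$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:origami}]
The stabilizer of the surface in $\SLZ$ defines a finite cover $\mathcal C$ of
the modular surface. The cusp neighborhood $\{y>1\}$ of the modular surface has
mass $3/\pi$. Its preimage is a disjoint union of cusp neighborhoods based at
surfaces of the $\SLZ$-orbit. Those of homological dimension at least $k$ have
total mass $3p_k/\pi$. Theorem~\ref{thm:Veech} and Lemma~\ref{lem:origami} give
the lower bound $p_k/(50\pi n^2)$, and $50\pi<160$.
\end{proof}

\subsection{Regular polygons}

We now test the accuracy of Theorem~\ref{thm:Veech}. Let $n=2g+1$. The orbit of
the double regular $n$-gon contains the surface $\omega$ given by Thurston's
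construction on a chain of $2g$ curves (\cite{Ve}, \cite{Le}). It has $g$
horizontal and $g$ vertical cylinders, all of modulus
$m=1/(2\cos(\pi/n))>1/2$. The derivatives of the two multitwists generate the
Hecke triangle group of type $(2,n,\infty)$. In particular, some word $\varphi$
in the multitwists has derivative a rotation by $\pm\pi/2$. The horodisk
$\{y>1\}$ gives a cusp neighborhood of mass
$$
\frac{2\cos(\pi/n)}{\pi(1-2/n)}>\frac12\,.
$$
Bouw and M\"oller \cite{BM} computed the exponents: they are $(2j-1)/(2g-1)$ for
$j=1,\dots,g$.

\begin{lemma}
For this surface, $R_1+\dots+R_g\leq3n\sum_{j=1}^g1/(2j-1)$.
\end{lemma}

\begin{proof}
The intersection matrix of the horizontal and vertical waist curves has singular
values $\sigma_j=2\cos(\pi j/n)$, for $1\leq j\leq g$. Its unit singular vectors
give combinations $a_j$ of the horizontal curves and $b_j$ of the vertical ones.
The planes $P_j$ spanned by $a_j$ and $b_j$ are symplectically orthogonal to one
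another, and $a_j\cdot b_j=\sigma_j$.

The planes $P_j$ are invariant under both multitwists. They are absolutely
irreducible and, since the $\sigma_j$ are distinct, pairwise non-isomorphic,
even for subgroups of finite index. By Deligne's theorem (\cite{De},
Proposition~1.13), the isotypic components of a polarized variation of Hodge
structure are sub-variations. Hence the $P_j$ are Hodge orthogonal. The
automorphism $\varphi$ is a Hodge isometry at $\omega$. It preserves $P_j$ and
exchanges the two families of curves up to sign, so it maps $a_j$ to $\pm b_j$.
Therefore $\|a_j\|^2=\|a_j\|\,\|b_j\|\geq\sigma_j$. It follows that the class
$c_\ell$ of least norm which extends $\ell\in\cL^*$ satisfies
$$
\|c_\ell\|^2\leq\sum_j\frac{\ell(a_j)^2}{\sigma_j}\,,\qquad\text{while}\qquad
q(\ell)=m\sum_j\ell(a_j)^2\,.
$$

We claim that $N(\ell)\leq3\|c_\ell\|^2$. Rescale a horizontal cylinder to
$\R/\Z\times[-m/2,m/2]$. There the harmonic representative of $c_\ell$ is the
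orthogonal sum of a rotation invariant form and of $df$, where $f$ has mean zero
on each closed leaf. Replacing $f$ by $(2|y|/m)f$ in every cylinder produces a
competitor for $N(\ell)$. By Wirtinger's inequality the energy is multiplied by
at most $(1+1/(\pi m))^2<3$, which proves the claim.

Consequently $R_1+\dots+R_g\leq6\sum_j1/\sigma_j$. The lemma follows from
$\sigma_j\geq2(n-2j)/n$.
\end{proof}

Theorem~\ref{thm:Veech} therefore yields
$$
\lambda_g\geq\frac1{300\,(2g+1)(1+\log g)}\,,
$$
to be compared with the true value $1/(2g-1)$.

\end{document}
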